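\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BD}{\mathbb D}
\newcommand{\rL}{\mathrm L}
\newcommand{\rH}{\mathrm H}
\newcommand{\rJ}{\mathrm J}
\newcommand{\sR}{\mathscr R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}
\newcommand{\CM}{\mathcal M}
\newcommand{\CE}{\mathcal E}
\newcommand{\CI}{\mathcal I}
\newcommand{\CR}{\mathcal R}
\newcommand{\CV}{\mathcal V}
\newcommand{\CH}{\mathcal H}
\newcommand{\fp}{\mathfrak p}
\newcommand{\pd}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
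\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Oscillons by periodic $\rL_p$ estimates:\\
Localized Faraday waves for the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A horizontally infinite layer of viscous liquid with a free surface is placed on a vertically vibrating plate. The three-dimensional free boundary Navier--Stokes equations are shown to possess oscillons, that is, time-periodic, axisymmetric solutions of finite energy that vanish at infinity, although the vibration is spatially uniform and the flat surface is linearly stable. An existence criterion is proved for arbitrary viscosity and vibration profile, and it is verified for small viscosity and a vibration with two frequencies in the ratio $2:3$. The linear theory rests on the transference of resolvent bounds to the torus, combined with a separate norm for the stationary mode.
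\end{abstract}

\section{Introduction}

A spatially uniform oscillation can sustain a response that is confined to a small part of space. The best known example occurs in the experiment of \textsc{Faraday} \cite{Fa}, in which a horizontal layer is shaken vertically. Besides patterns that fill the container, one observes isolated circular structures that alternate between a peak and a crater. These \emph{oscillons} were found in granular layers by \textsc{Umbanhowar}, \textsc{Melo} and \textsc{Swinney} \cite{UMS}, then in suspensions \cite{Li}, and in Newtonian liquids under two-frequency vibration by \textsc{Arbell} and \textsc{Fineberg} \cite{AF}. We investigate whether the equations of motion of a Newtonian liquid have such solutions.

In the frame of the plate, the liquid occupies the region $\{x=(x',x_3)\in\BR^3\mid -b<x_3<\eta(x',t)\}$ and obeys
\begin{equation}\label{NS}
\left\{\begin{aligned}
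\pd_tu+u\cdot\nabla u-\nu\Delta u+\nabla\fp=0,\qquad \dv u&=0 &&\text{for }-b<x_3<\eta,\\
S(u,\fp)N+\big((g+af(t))\eta-\sigma\CH(\eta)\big)N&=0&&\text{for }x_3=\eta,\\
\pd_t\eta-u\cdot N&=0&&\text{for }x_3=\eta,\\
u&=0&&\text{for }x_3=-b.
\end{aligned}\right.
\end{equation}
Here $\fp$ is the deviation from the hydrostatic pressure, and
\[
S(u,\fp)=\nu\BD u-\fp\,\mathrm I,\quad \BD u=\nabla u+(\nabla u)^\top,\quad
N=(-\nabla'\eta,1),\quad \CH(\eta)=\dv'\frac{\nabla'\eta}{\sqrt{1+|\nabla'\eta|^2}}.
\]
Viscosity $\nu$, gravity $g$, surface tension $\sigma$ and depth $b$ are positive constants. The acceleration of the plate is $af(t)$, where $f$ has mean zero and, after a scaling, period $2\pi$. The flat state $(u,\fp,\eta)=0$ is a solution for every $a$. By an oscillon we mean a non-stationary, time-periodic, axisymmetric solution of finite energy that tends to the flat state as $|x'|\to\infty$.

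We prove that oscillons exist. Let $f(t)=2\cos2t+2\varepsilon\cos3t$ with $\varepsilon\neq0$ and $\nu$ small, and let $(g,\sigma,b)$ avoid one explicit hypersurface. Then the flat state is linearly stable for $a$ below a threshold $a_c$, at which a neutral mode $\zeta(t)\e^{i\xi\cdot x'}$ with $|\xi|=k_c$ appears. For every $a$ slightly below $a_c$ there is an oscillon with
\begin{equation}\label{shape}
\eta(x',t)=c_*\sqrt{a_c-a}\;\zeta(t)\,J_0(k_c|x'|)+O\big((a_c-a)^{2/3}\big),\qquad c_*\neq0,
\end{equation}
uniformly in $(x',t)$, where $J_0$ is the Bessel function. This is Theorem \ref{thm:main}. To our knowledge, no spatially localized time-periodic solution of \eqref{NS} has been constructed before, for any $f$.

Let us recall what is known. The linearization of \eqref{NS} was analyzed by \textsc{Benjamin} and \textsc{Ursell} \cite{BU} without viscosity, and by \textsc{Kumar} and \textsc{Tuckerman} \cite{KT,Ku} with viscosity. Amplitude equations for spatially periodic patterns were derived formally, for example in \cite{CV,SG}. That a second frequency permits three-wave interactions, which a subharmonic response to a single frequency forbids, was exploited by \textsc{Edwards} and \textsc{Fauve} \cite{EF}. For the nonlinear system, \textsc{Altizio}, \textsc{Tice}, \textsc{Wu} and \textsc{Yasuda} \cite{ATWY} identified a parameter regime in which the flat state is stable under horizontally periodic perturbations. Time-periodic free boundary flows \cite{EKS1} and localized traveling waves \cite{LT} have been obtained as responses to small prescribed forces. In \eqref{NS} there is no such source, and the localization has to be created by the nonlinearity.

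The theory of oscillons has been developed for model equations; see \cite{Kn} for a survey of open problems on localized states, and \cite{ANR}. In particular, \textsc{McQuighan} and \textsc{Sandstede} \cite{MS} constructed oscillons for the planar forced Ginzburg--Landau equation. The mechanism behind \eqref{shape} is due to \textsc{Lloyd} and \textsc{Sandstede} \cite{LS}, who showed that a quadratic term in the Swift--Hohenberg equation produces stationary spots with a Bessel profile. Their proof treats the radius as an evolution variable, following \textsc{Scheel} \cite{Sch}. This approach was carried over to static ferrofluid surfaces in \cite{HLT}.

For \eqref{NS} one faces a quasilinear, time-dependent problem in which $0$ belongs to the spectrum of the linearization, because long waves relax arbitrarily slowly. We therefore use the idea of \textsc{Eiter}, \textsc{Kyed} and \textsc{Shibata} \cite{EKS}. They obtain periodic estimates of maximal regularity type directly from resolvent bounds by the transference principle, and they place the finitely many remaining time modes in function spaces of their own. In our case the remaining mode is the stationary one. Its surface elevation loses a factor $|\xi|^{-1}$ at small horizontal frequencies $\xi$.

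We apply this idea for each $\xi$ separately. All nonlinear terms are then dominated by scalar convolutions in $\xi$, and the spot can be found by a contraction argument, without radial dynamics. Two observations make this work. First, the convolution of two measures concentrated near the circle $|\xi|=k_c$ is smooth near that circle, so that the problem reduces to one quadratic equation for a real number. Second, a standing wave exerts no mean horizontal force. This cancels the factor $|\xi|^{-1}$ in the only term in which it would be fatal.

The linear theory is contained in Section \ref{sec:lin}. In Section \ref{sec:osc} we show that oscillons exist whenever the threshold is nondegenerate and one coefficient $\beta$ does not vanish (Theorem \ref{thm:crit}). In Section \ref{sec:two} we verify these conditions for two-frequency vibration. We make no assertion about the stability of the oscillons or their rate of decay. The subharmonic response to a single frequency, for which $\beta=0$, is not covered.

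\section{Notation and preliminaries}

\subsection{General notation}
We set $I=(-b,0)$ and $\Omega=\BR^2\times I$, with coordinates $(x',z)$. Vectors are written as $v=(v',v_3)$. The product $v\cdot w$ is bilinear, while $(\cdot,\cdot)$ and $\|\cdot\|$ are the scalar product and the norm of $\rL_2(I)$. The letters $c,C$ denote positive constants whose values may vary.

The horizontal Fourier transform is normalized by $\phi(x')=\int\hat\phi(\xi)\e^{i\xi\cdot x'}\dd\xi$, so that $\widehat{\phi\psi}=\hat\phi*\hat\psi$. For $\xi\in\BR^2\setminus\{0\}$ we write
\[
k=|\xi|,\qquad K=1+k,\qquad \nabla_\xi=(i\xi,\pd_z),\qquad G_k=g+\sigma k^2,\qquad m_k=\frac{\coth kb}{k}.
\]
Note that $m_k$ is comparable to $K/k^2$. The operators $\Delta_\xi$, $\BD_\xi$, $S_\xi$ are formed with $\nabla_\xi$. The space $\rH^j_\xi$ is $\rH^j_2(I)$ with the norm $\|\phi\|_{j,\xi}=\sum_{l\le j}K^{j-l}\|\pd_z^l\phi\|$. Korn's inequality in the layer \cite{Be1} and the trace inequality take the form
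\begin{align}
\CE(v):=\tfrac\nu2\|\BD_\xi v\|^2&\ge c\nu\|v\|_{1,\xi}^2&&\text{if }v(-b)=0,\label{korn}\\
|\phi(0)|^2&\le C\big(\rho\|\phi\|^2+\rho^{-1}\|\pd_z\phi\|^2\big)&&\text{if }\rho\ge1,\label{trace}
\end{align}
with constants depending only on $b$.

\subsection{Time-periodic framework}
The torus $\BT=\BR/2\pi\BZ$ carries the normalized Haar measure, and $\langle\phi,\psi\rangle=\int_\BT\phi\psi\,\dd t$. We write $\phi=\sum_n\phi_n\e^{int}$, and call $\phi_S=\phi_0$ and $\phi_\perp=\phi-\phi_S$ the stationary and the oscillatory part. Throughout, $2\le p<\infty$. We use the spaces
\begin{align*}
E_0&=\rL_p(\BT,\rL_2(I)),& E_1&=\rH^{1/2}_p(\BT,\rL_2(I))\cap\rL_p(\BT,\rH^1_\xi),\\
E_2&=\rH^1_p(\BT,\rL_2(I))\cap\rL_p(\BT,\rH^2_\xi),& E_*&=\rH^1_p(\BT,\rH^1_\xi)\cap\rL_p(\BT,\rH^2_\xi).
\end{align*}
Only their norms $\|\cdot\|_{E,\xi}$ depend on $\xi$.

\begin{lem}\label{lem:prod}
The embeddings $E_*\subset E_2\subset C(\BT,\rH^1_\xi)$ and the maps $\nabla_\xi\colon E_2\to E_1$, $\nabla_\xi\colon E_1\to E_0$ are bounded uniformly in $\xi$. If $E$ is any of the four spaces, then
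\[
\|\phi\psi\|_{E,\xi_1+\xi_2}\le C\|\phi\|_{E_*,\xi_1}\|\psi\|_{E,\xi_2}.
\]
\end{lem}

\begin{proof}
For the derivatives in $z$, the first assertion consists of the trace theorem in time and the mixed derivative embedding $E_2\subset\rH_p^{1/2}(\BT,\rH^1_2(I))$. For the powers of $K$, use that the norms of $C(\BT,\rL_2)$ and $\rH^{1/2}_p(\BT,\rL_2)$ are bounded by a multiple of the geometric mean of those of $\rL_p(\BT,\rL_2)$ and $\rH^1_p(\BT,\rL_2)$.

Since $\rH^1_2(I)\subset\rL_\infty(I)$ and $K$ is subadditive, we have, omitting the indices $\xi_1+\xi_2$, $\xi_1$, $\xi_2$,
\[
\|\phi\psi\|_j\le C\|\phi\|_1\|\psi\|_j\quad(j=0,1),\qquad
\|\phi\psi\|_2\le C(\|\phi\|_1\|\psi\|_2+\|\phi\|_2\|\psi\|_1).
\]
This gives the product estimate in all norms of integer order in time. Complex interpolation between $\rL_p(\BT,\rL_2)$ and $\rH^1_p(\BT,\rL_2)$ gives the remaining one.
\end{proof}

\subsection{$\sR$-boundedness and transference}
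A family of operators between Hilbert spaces is $\sR$-bounded if and only if it is bounded. The following is therefore a special case of \cite[Corollary 2.3]{EKS}, which combines the theorem of \textsc{Weis} \cite{We} with the transference principle of \textsc{de Leeuw} \cite{dL}, \cite[Proposition 5.7.1]{HNVW}.

\begin{thm}\label{thm:transf}
Let $X_1,X_2$ be Hilbert spaces, and let $M\in C^1(\BR,\mathscr L(X_1,X_2))$ satisfy $\|M(\tau)\|+\|\tau M'(\tau)\|\le r_0$ on $\BR$. Then $\phi\mapsto\sum_nM(n)\phi_n\e^{int}$ is bounded from $\rL_p(\BT,X_1)$ to $\rL_p(\BT,X_2)$ with norm at most $C_pr_0$.
\end{thm}

\section{Maximal $\rL_p$ regularity for the periodic Stokes problem in a layer}\label{sec:lin}

\subsection{Estimates uniform in the horizontal frequency}
For $\xi\ne0$ we consider the time-periodic problem
\begin{equation}\label{lin}
\left\{\begin{aligned}
\pd_tv-\nu\Delta_\xi v+\nabla_\xi q&=F,&\nabla_\xi\cdot v&=0&&\text{in }\BT\times I,\\
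S_\xi(v,q)e_3+G_k\eta e_3&=h,&\pd_t\eta&=v_3&&\text{for }z=0,\\
&&v&=0&&\text{for }z=-b,
\end{aligned}\right.
\end{equation}
where $h$ is given on $\BT\times I$. For $U=(v,\eta)$ and $H=(F,h)$ we set
\[
|\eta|_\xi=K^{3/2}\big(\|\pd_t\eta\|_{\rL_p(\BT)}+k\|\eta\|_{\rL_p(\BT)}\big),\quad
|U|_\xi=\|v\|_{E_2,\xi}+|\eta|_\xi,\quad
|H|_\xi=\|F\|_{E_0}+\|h\|_{E_1,\xi}.
\]
As $k\to0$, the norm $|U|_\xi$ controls $\eta_\perp$, but only $k\eta_S$. We therefore also need
\begin{equation}\label{sharp}
|U|^\sharp_\xi:=|U|_\xi+|\eta_S|\le(1+k^{-1})|U|_\xi.
\end{equation}
The group $O(2)$ acts on $\xi$ and on the horizontal components of vectors.

\begin{thm}\label{thm:mr}
For $\xi\neq0$ and $H\in E_0^3\times E_1^3$, problem \eqref{lin} has a unique solution $U=\CS(\xi)H\in E_2^3\times\rH^1_p(\BT)$, $q\in\rL_p(\BT,\rH^1_\xi)$. It satisfies
\[
|U|_\xi+\|\nabla_\xi q\|_{E_0}\le C|H|_\xi
\]
with $C$ independent of $\xi$. The map $\xi\mapsto\CS(\xi)$ is real analytic and $O(2)$-equivariant.
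\end{thm}

We begin with the resolvent problem. Estimates of this type go back to \textsc{Beale} \cite{Be2}. We give the proof because uniformity near $(\xi,\lambda)=(0,0)$ matters.

\begin{lem}\label{lem:res}
There is a sector $\Sigma=\{\lambda\neq0\mid\re\lambda>-\varepsilon_1|\lambda|\}$, $\varepsilon_1>0$, with the following property. Let $\lambda\in\Sigma\cup\{0\}$, $\xi\ne0$, $F\in\rL_2(I)^3$, $h\in\BC^3$ and $\rho=K+|\lambda|^{1/2}$. Then \eqref{lin}, with $\pd_t$ replaced by $\lambda$, has a unique solution, which is holomorphic in $\lambda\in\Sigma$, and
\[
|\lambda|\|v\|+\|v\|_{2,\xi}+\|\nabla_\xi q\|+(|\lambda|+k)K^{3/2}|\eta|\le CR,\qquad R:=\|F\|+\rho^{1/2}|h|.
\]
\end{lem}

\begin{proof}
Let $\CV=\{v\in\rH^1_2(I)^3\mid\nabla_\xi\cdot v=0,\ v(-b)=0\}$. For $\lambda\ne0$ we eliminate $\eta$ and obtain the weak formulation
\[
\mathfrak a(v,\phi):=\lambda(v,\phi)+\tfrac\nu2(\BD_\xi v,\BD_\xi\phi)+\lambda^{-1}G_kv_3(0)\overline{\phi_3(0)}=(F,\phi)+h\cdot\overline{\phi(0)},\qquad\phi\in\CV.
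\]
We have $\mathfrak a(v,v)=\lambda A+\bar\lambda B+\CE(v)$ with $A=\|v\|^2$ and $B=G_k|v_3(0)/\lambda|^2$. Since $|v_3(0)|^2\le2\|v_3\|\|\pd_zv_3\|\le kA$, inequality \eqref{korn} yields
\[
|\lambda|\min(A,B)\le|\lambda|\sqrt{AB}\le CK^{3/2}A\le C\CE(v).
\]
Moreover, $|\lambda||A-B|\le|\mathfrak a(v,v)|+\CE(v)$. Hence $|\lambda|(A+B)\le|\mathfrak a(v,v)|+C\CE(v)$. The real part of $\mathfrak a(v,v)$ gives $\CE(v)\le|\mathfrak a(v,v)|+\varepsilon_1|\lambda|(A+B)$. For small $\varepsilon_1$ we conclude
\[
|\mathfrak a(v,v)|\ge c(\rho^2\|v\|^2+\|\pd_zv\|^2),
\]
and the Lax--Milgram lemma applies. For $\lambda=0$ we drop the term with $\lambda^{-1}$ and apply it on $\CV_0=\{v\in\CV\mid v_3(0)=0\}$. Then $G_k\eta$ is the Lagrange multiplier of the constraint $v_3(0)=0$. In both cases \eqref{trace} gives $\rho^2\|v\|+\rho\|\pd_zv\|\le CR$.

The weak solution satisfies the differential equations with a distribution $q$. From $\pd_z^2v_3=-i\xi\cdot\pd_zv'$ and the third equation we get $\|\pd_z^2v_3\|+\|\pd_zq\|\le CR$. The horizontal equations show that $kq=\pd_zw+r$ with $K\|w\|+\|r\|\le CR$. Divide $I$ into intervals of length comparable to $1/K$, and compare $q$ on each of them with its average against a bump function. Poincar\'e's inequality and an integration by parts give
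\[
k\|q\|\le C(\|\pd_zq\|+K\|w\|+\|r\|)\le CR.
\]
The horizontal equations now bound $\pd_z^2v'$. The bounds for $\eta$ follow from \eqref{trace}, applied with $K$ in place of $\rho$, and from $\lambda\eta=v_3(0)$ and $G_k\eta=h_3+q(0)-2\nu\pd_zv_3(0)$. Finally, the solution is holomorphic in the weak norms and locally bounded in the strong ones, hence holomorphic in the latter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mr}]
We follow the scheme of \cite[Theorem 3.1]{EKS}. For $\lambda\in\Sigma$ and $(F,h^0,h^1)\in\rL_2(I)^3\times\rL_2(I)^3\times(\rH^1_\xi)^3$, let $\mathcal A(\lambda)(F,h^0,h^1)$ be the solution from Lemma \ref{lem:res} with boundary value
\[
\int_I\e^{(K+\sqrt\lambda)z}\Big[\Big(1+\frac zb\Big)(h^0+Kh^1+\pd_zh^1)+\frac{h^1}b\Big]\dd z.
\]
This vector equals $h(0)$ if $(h^0,h^1)=(\sqrt\lambda h,h)$. In general its modulus is at most $C\rho^{-1/2}(\|h^0\|+\|h^1\|_{1,\xi})$. Hence the operators that map $(F,h^0,h^1)$ to $\lambda v\in\rL_2$, $v\in\rH^2_\xi$, $\nabla_\xi q\in\rL_2$, $\lambda K^{3/2}\eta$ and $kK^{3/2}\eta$ are holomorphic and bounded on $\Sigma$, uniformly in $\xi$. Restrict them to $\lambda=i\tau$ and multiply by a smooth function that vanishes near $\tau=0$ and equals $1$ for $|\tau|\ge1$. By Cauchy's estimate, Theorem \ref{thm:transf} applies. It yields the asserted bound for the oscillatory part
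\[
\sum_{n\ne0}\mathcal A(in)\big(F_n,(in)^{1/2}h_n,h_n\big)\e^{int}.
\]
The stationary part is given by Lemma \ref{lem:res} with $\lambda=0$. Uniqueness holds mode by mode, and it implies equivariance.

It suffices to prove analyticity along $\xi=ke_1$, near a given $k_*>0$. Substitute $v=(k_*\tilde v_1/k,\tilde v_2,\tilde v_3)$. Then \eqref{lin} at $ke_1$ becomes \eqref{lin} at $k_*e_1$ with data $H+P(k)(\tilde v,q,\eta)$. By Lemma \ref{lem:prod}, $P(k)$ is bounded into $E_0^3\times E_1^3$. It is rational in $k$ and vanishes at $k_*$, so a Neumann series completes the proof.
\end{proof}

\subsection{The symbol of the free surface}
For $\lambda\in\BC\setminus(-\infty,0)$, let $\Psi=\Psi_{\xi,\lambda}\in\CV$ be the solution of $\lambda\Psi-\nu\Delta_\xi\Psi+\nabla_\xi q=0$ with $\Psi_3(0)=1$ and vanishing tangential stress at $z=0$. Let $B_k(\lambda)$ be its normal stress at $z=0$. Explicitly, $\Psi=(ik^{-2}\xi\,\pd_zW,W)$, where $W=W_{k,\lambda}$ solves
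\begin{equation}\label{W}
\begin{gathered}
\big(\lambda-\nu(\pd_z^2-k^2)\big)(\pd_z^2-k^2)W=0,\\
W(-b)=\pd_zW(-b)=0,\qquad W(0)=1,\qquad\pd_z^2W(0)=-k^2,
\end{gathered}
\end{equation}
and $k^2B_k(\lambda)=(\lambda+3\nu k^2)\pd_zW(0)-\nu\pd_z^3W(0)$. We define
\[
D_k(\lambda)=G_k+\lambda B_k(\lambda).
\]
Up to normalization, this is the dispersion function of \cite{KT,Ku}. Testing \eqref{lin} with $\Psi_{-\xi,in}$ and using Green's formula, we obtain
\begin{equation}\label{recip}
D_k(in)\eta_n=\Lambda_{\xi,n}(H):=\int_IF_n\cdot\Psi_{-\xi,in}\,\dd z+h_n(0)\cdot\Psi_{-\xi,in}(0).
\end{equation}
For $\lambda=0$, problem \eqref{W} is uniquely solvable also at $k=0$, so that $W_{k,0}=W_{0,0}+O(k^2)$ in $C^1(\bar I)$. For bounded $k$, formula \eqref{recip} thus identifies the singular part of the stationary elevation:
\begin{equation}\label{sing}
\Big|\eta_S+\frac{i\xi\cdot\CM H}{gk^2}\Big|\le C|H|_\xi,\qquad
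\CM H:=\int_IF_S'\,\pd_zW_{0,0}\,\dd z+h_S'(0)\,\pd_zW_{0,0}(0)\in\BC^2.
\end{equation}

\begin{lem}\label{lem:D}
In the following statements the constants are independent of $\nu$.

\textup{(1)} For $\re\lambda\ge0$ we have $D_k(\lambda)\ne0$ and $|D_k(\lambda)|\ge m_k|\lambda|^2-G_k$. For all $k>0$ and real $\tau,\tilde\tau$ with $\tilde\tau\ge|\tau|$, we have $D_k(-i\tau)=\overline{D_k(i\tau)}$ and
\begin{gather}
|\im D_k(i\tau)|\ge c\nu K^2m_k|\tau|,\qquad
\re\big(D_k(i\tau)-D_k(i\tilde\tau)\big)\ge m_k(\tilde\tau^2-\tau^2),\label{Dlow}\\
|\pd_\tau D_k(i\tau)|\le Cm_k(\nu K^2+|\tau|).\label{Dup}
\end{gather}

\textup{(2)} Let $k$ lie in a small complex neighborhood of a compact subset of $(0,\infty)$, let $|\arg\lambda|\le3\pi/4$, and let $|\lambda|/\nu$ be large. With $\kappa=(k^2+\lambda/\nu)^{1/2}$ we have
\begin{gather}
W=A_1\sinh k(z+b)+A_2\cosh k(z+b)+A_3\e^{-\kappa(z+b)}+A_4\e^{\kappa z},\label{BL}\\
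A_1=\frac1{\sinh kb}+O(\kappa^{-1}),\qquad A_2,A_3=O(\kappa^{-1}),\qquad A_4=O(\kappa^{-2}).\notag
\end{gather}
The function $D_k(\lambda)$ is holomorphic in $(k,\lambda)$ there, and
\begin{equation}\label{Dexp}
D_k(\lambda)=G_k+m_k\lambda^2+\frac{\sqrt\nu\,\lambda^{3/2}}{\sinh^2kb}+O(\nu|\lambda|).
\end{equation}
\end{lem}

\begin{proof}
(1) Let $\phi_j$ be an $\rL_2$-orthonormal eigenbasis of the form $\CE$ on $\CV_0$, with eigenvalues $\mu_j>0$. The field $\Psi_0:=\Psi_{\xi,0}$ minimizes $\CE$ in $\CV$ subject to $v_3(0)=1$. We have
\[
\Psi_{\xi,\lambda}=\Psi_0-\sum_j\frac{\lambda(\Psi_0,\phi_j)}{\lambda+\mu_j}\phi_j,\qquad
B_k(\lambda)=\CE(\Psi_0)+\lambda(\Psi_{\xi,\lambda},\Psi_0).
\]
The component of $\Psi_0$ orthogonal to all $\phi_j$ is the potential flow
\begin{equation}\label{pot}
\Psi^{\rm pot}_\xi=\nabla_\xi\frac{\cosh k(z+b)}{k\sinh kb},\qquad\|\Psi^{\rm pot}_\xi\|^2=m_k,\qquad\Psi^{\rm pot}_\xi(0)=(im_k\xi,1).
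\end{equation}
With $c_j=|(\Psi_0,\phi_j)|^2$ it follows that
\[
D_k(\lambda)=G_k+\CE(\Psi_0)\lambda+\lambda^2\Big(m_k+\sum_j\frac{c_j\mu_j}{\lambda+\mu_j}\Big).
\]
By \eqref{korn}, and by comparison with the field generated by $W=(1+z/b)^2\e^{kz}$,
\[
c\nu K^2\Big(m_k+\sum_jc_j\Big)\le\CE(\Psi_0)\le C\nu K^2m_k.
\]
The representation shows that $\re(D_k/\lambda)>0$ and $\re((D_k-G_k)/\lambda^2)\ge m_k$ for $\re\lambda\ge0$, $\lambda\ne0$. The inequalities \eqref{Dlow} and \eqref{Dup} follow from it term by term.

(2) The general solution of the equation in \eqref{W} is \eqref{BL}, and $\re\kappa\ge|\kappa|/3$. Up to exponentially small coefficients, the boundary conditions read
\[
A_2+A_3=0,\quad A_3=\frac k\kappa A_1,\quad A_1\sinh kb+A_2\cosh kb+A_4=1,\quad A_4=-\frac{2k^2}{\kappa^2-k^2}.
\]
The matrix of this system has an invertible limit as $\kappa\to\infty$. This gives holomorphy and the bounds for the $A_j$. Since $\nu=O(\lambda\kappa^{-2})$, we further get
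\[
\frac{kB_k(\lambda)}{\lambda}=A_1\cosh kb+A_2\sinh kb+O(\kappa^{-2})=\coth kb+\frac{k}{\kappa\sinh^2kb}+O(\kappa^{-2}),
\]
which is \eqref{Dexp}.
\end{proof}

\section{On localized periodic waves below the Faraday threshold}\label{sec:osc}

\subsection{Problem and main result}
In this section $\nu>0$ is arbitrary, and $f\in\rL_p(\BT)$ is real with $f_S=0$. We transform \eqref{NS} to $\Omega$ as in \cite{Be2}. Define extensions $\eta^{\rm h}$ and $\theta$ of $\eta$ by $\widehat{\eta^{\rm h}}=\e^{kz}\hat\eta$ and $\theta=(1+z/b)\eta^{\rm h}$. Let $\Phi(x',z,t)=(x',z+\theta)$ and $\rJ=1+\pd_z\theta$. The new unknowns $v$ and $q$ are given by
\[
u\circ\Phi=w:=\rJ^{-1}(\nabla\Phi)v=\rJ^{-1}\big(v+(v\cdot\nabla\theta)e_3\big),\qquad\fp\circ\Phi=q+af\eta^{\rm h}.
\]
Derivatives transform into $\pd_j^\theta=\pd_j-\rJ^{-1}(\pd_j\theta)\pd_z$ for $j=1,2,3,t$. We multiply the momentum equation by $(\nabla\Phi)^\top$. We multiply the stress condition by $e_j+(\pd_j\theta)e_3$, $j=1,2$, and by $N/|N|^2$, where now $N=(-\nabla'\theta,1)$. If $\nabla\theta$ is small, \eqref{NS} becomes
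\begin{equation}\label{flat}
\left\{\begin{aligned}
\pd_tv-\nu\Delta v+\nabla q+af\nabla\eta^{\rm h}&=-F(U),&\dv v&=0&&\text{in }\BT\times\Omega,\\
S(v,q)e_3+(g-\sigma\Delta')\eta\,e_3&=-h(U),&\pd_t\eta&=v_3&&\text{for }z=0,
\end{aligned}\right.
\end{equation}
with $v=0$ for $z=-b$. Here $U=(v,\eta)$ and
\begin{align*}
F(U)&=(\nabla\Phi)^\top\big(\pd_t^\theta w+w\cdot\nabla^\theta w-\nu\nabla^\theta\cdot\nabla^\theta w\big)-\pd_tv+\nu\Delta v,\\
h_j(U)&=\nu\big(e_j+(\pd_j\theta)e_3\big)\cdot(\BD^\theta w)N-\nu(\BD v)_{j3}\qquad(j=1,2),\\
h_3(U)&=\nu|N|^{-2}N\cdot(\BD^\theta w)N-2\nu\pd_zv_3-\sigma\big(\CH(\theta)-\Delta'\theta\big).
\end{align*}
The map $\CN=(F,h)$ involves neither $q$ nor $a$. Expanding the coefficients in powers of $\nabla\theta$, we write $\CN(U)=\sum_{j\ge2}\CN_j(U,\dots,U)$ with symmetric $j$-linear maps $\CN_j$. The symbol $Q$ of the quadratic part is defined by
\[
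\CN_2(U_1\e^{i\xi_1\cdot x'},U_2\e^{i\xi_2\cdot x'})=Q_{\xi_1,\xi_2}(U_1,U_2)\e^{i(\xi_1+\xi_2)\cdot x'}.
\]

The linearization of \eqref{flat} has a nontrivial Floquet solution, that is, one of the form $\e^{\lambda t+i\xi\cdot x'}$ times a $2\pi$-periodic function, with $\re\lambda\ge0$ if and only if
\[
L(k,a,\lambda)=D_k(\lambda+\pd_t)+af\colon\ \rH^2_2(\BT)\to\rL_2(\BT)
\]
is not injective. By Lemma \ref{lem:D} this operator is Fredholm of index zero. We call the flat state \emph{linearly stable} at $a$ if $L(k,a,\lambda)$ is injective for all $k>0$ and $\re\lambda\ge0$. We write $L(k,a)=L(k,a,0)$ and assume that there are $k_c,a_c>0$ with the following properties.

\begin{itemize}
\item[(A1)] $L(k,a_c)$ is injective for $k\ne k_c$, and the kernel of $L(k_c,a_c)$ is spanned by a real function $\zeta\neq0$.
\end{itemize}
The kernel of the adjoint $D_{k_c}(-\pd_t)+a_cf$ is then spanned by a real function $\zeta^*$. Since $f_S=0$, the function $\zeta$ is not constant.
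\begin{itemize}
\item[(A2)] $\langle f\zeta,\zeta^*\rangle\ne0$, and the neutral curve satisfies $a_N'(k_c)=0<a_N''(k_c)$.
\end{itemize}
The neutral curve is the set near $(k_c,a_c)$ on which $L(k,a)$ is not injective. The first condition in (A2) makes it an analytic graph $a=a_N(k)$; see the proof of Lemma \ref{lem:split}.

For $|\xi|=k_c$ let $U_\xi=(\sum_nin\,\zeta_n\Psi_{\xi,in}\e^{int},\zeta)$ be the neutral mode. Choose $\xi_1,\xi_2$ with $|\xi_1|=|\xi_2|=|\xi_1+\xi_2|=k_c$.
\begin{itemize}
\item[(A3)] $\displaystyle\beta:=\sum_n\Lambda_{\xi_1+\xi_2,n}\big(Q_{\xi_1,\xi_2}(U_{\xi_1},U_{\xi_2})\big)\,\zeta^*_{-n}\ne0$.
\end{itemize}

\begin{thm}\label{thm:crit}
Assume \textup{(A1)--(A3)}. For every $a<a_c$ sufficiently close to $a_c$, problem \eqref{NS} has a $2\pi$-periodic, $O(2)$-invariant solution with
\begin{gather*}
u\circ\Phi\in\rH^1_p(\BT,\rL_2(\Omega)^3)\cap\rL_p(\BT,\rH^2_2(\Omega)^3),\qquad\nabla(\fp\circ\Phi)\in\rL_p(\BT,\rL_2(\Omega)^3),\\
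\eta\in\rH^1_p(\BT,\rH^{3/2}_2(\BR^2))\cap\rL_p(\BT,\rH^{5/2}_2(\BR^2)).
\end{gather*}
The functions $u$, $\eta$, $\nabla'\eta$ are continuous and tend to zero uniformly as $|x'|\to\infty$. The expansion \eqref{shape} holds uniformly on $\BR^2\times\BT$, with $c_*\ne0$ independent of $a$.
\end{thm}

We now fix the functional setting. For fields on $\BT\times\Omega$ we define the majorants $|U|(\xi)=|\hat U(\xi)|_\xi$, $|U|^\sharp(\xi)=|\hat U(\xi)|^\sharp_\xi$ and $|H|(\xi)=|\hat H(\xi)|_\xi$. Let $X$ and $Y$ be the Banach spaces of real, $O(2)$-invariant fields $U$ and $H$ for which $|U|$ and $|H|$, respectively, belong to $\rL_1(\BR^2)\cap\rL_\infty(\BR^2)$. By \eqref{sharp},
\begin{equation}\label{sharp2}
\big\||U|^\sharp\big\|_{\rL_1}+\big\||U|^\sharp\big\|_{\rL_{3/2}}\le C\|U\|_X.
\end{equation}

\begin{lem}\label{lem:N}
For $j\ge2$ we have, pointwise in $\xi$,
\[
|\CN_j(U_1,\dots,U_j)|\le C^j\sum_{l=1}^j|U_1|^\sharp*\dots*|U_{l-1}|^\sharp*|U_l|*|U_{l+1}|^\sharp*\dots*|U_j|^\sharp.
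\]
The bounded bilinear map $Q_{\xi_1,\xi_2}$ depends smoothly on $\xi_1,\xi_2\ne0$.
\end{lem}

\begin{proof}
Since $\|\hat\theta\|_{j,\xi}\le CK^{j-1/2}|\hat\eta|$, we have
\[
\|\nabla_\xi\hat\theta\|_{E_*,\xi}\le C|U|^\sharp(\xi),\qquad
\|\xi\hat\theta\|_{E_*,\xi}+\|\pd_t\hat\theta\|_{\rL_p(\BT,\rH^2_\xi)}\le C|U|(\xi).
\]
All coefficients in $\CN$ are power series in $\nabla\theta$ with positive radius of convergence. We apply Lemma \ref{lem:prod} under the convolution integrals. It bounds the terms of $w$ in $E_2$, those of $\nabla^\theta w$ and $\CH(\theta)$ in $E_1$, and those of $\pd_tw$ and $\nabla^\theta\cdot\nabla^\theta w$ in $E_0$. The terms of $w\cdot\nabla^\theta w$ and $\pd_t\theta\,\pd_zw$ are bounded in $E_0$ because $E_2\subset C(\BT,\rH^1_\xi)$. Every monomial contains $v$ or $\nabla'\theta$, possibly differentiated, and this factor is controlled without $\sharp$. The last assertion follows from the form of the coefficients.
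\end{proof}

\subsection{The linear problem with vibration}
Set $\CK_\xi\eta=\CS(\xi)\big(f\eta\,\nabla_\xi\e^{kz},0\big)$. After Fourier transformation, \eqref{flat} with a given right-hand side $H$ reads
\begin{equation}\label{vib}
U+a\CK_\xi\eta=\CS(\xi)H.
\end{equation}

\begin{lem}\label{lem:split}
There is a compact interval $\CI\subset[\frac34k_c,\frac54k_c]$ centered at $k_c$ such that the following holds for all $a<a_c$ close to $a_c$. For every $\xi\neq0$, equation \eqref{vib} has the unique solution
\begin{equation}\label{split}
U=1_\CI(k)\frac{\ell_{\xi,a}(H)}{e(k,a)}U_{\xi,a}+\CS_a^{\rm r}(\xi)H,\qquad|\CS_a^{\rm r}(\xi)H|_\xi\le C|H|_\xi,
\end{equation}
with $C$ independent of $(\xi,a)$. The functional $\ell_{\xi,a}$, the field $U_{\xi,a}$ and the real function $e$ are analytic near $\{k\in\CI,\ a=a_c\}$, and $e(k,a)$ is the product of $a_N(k)-a$ and a nonvanishing analytic function. Both terms in \eqref{split} preserve reality and $O(2)$-invariance. For $k=k_c$,
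\begin{equation}\label{crit}
U_{\xi,a_c}=U_\xi,\qquad\ell_{\xi,a_c}(H)=\sum_n\Lambda_{\xi,n}(H)\zeta^*_{-n}.
\end{equation}
For $k\le k_c/2$ the solution satisfies \eqref{sing}.
\end{lem}

\begin{proof}
By \eqref{recip}, the surface component of $\CK_\xi\eta$ is $\tilde\eta=D_k(\pd_t)^{-1}(f\eta)$. Let $\eta^0$ be the surface component of $\CS(\xi)H$. Then \eqref{vib} is equivalent to
\[
T(k,a)\eta:=\eta+aD_k(\pd_t)^{-1}(f\eta)=\eta^0,\qquad U=\CS(\xi)H-a\CK_\xi\eta.
\]
Theorem \ref{thm:mr} gives
\[
|\CK_\xi\eta|_\xi\le C\min(k,\sqrt k)\|\eta\|_{C(\BT)}\le CK^{-1}|\eta|_\xi.
\]
Hence $T(k,a)-\mathrm I$ is compact on $\rH^1_p(\BT)$ and analytic in $(k,a)$, and it is small in the norm $|\cdot|_\xi$ for large $k$. It is also small for small $k$. Indeed, if $\tilde v$ is the velocity of $\CK_\xi\eta$, then
\[
\pd_t\tilde\eta=-i\xi\cdot\int_I\tilde v'\,\dd z,\qquad\tilde\eta_S=G_k^{-1}(f\eta_\perp)_S,
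\]
where we used $f_S=0$. For bounded $k$ this shows $|\tilde\eta|_\xi\le Ck|\eta|_\xi$ and $|\tilde\eta_S|\le C|\eta|_\xi$. Together with (A1), we see that $T(k,a)^{-1}$ is uniformly bounded in $|\cdot|_\xi$ outside any given neighborhood of $k_c$, if $a$ is close to $a_c$. This proves \eqref{split} for $k\notin\CI$. The bound for $\tilde\eta_S$ shows that \eqref{sing} persists.

The range of $T(k_c,a_c)$ is the kernel of the functional $\ell_c=\langle\,\cdot\,,D_{k_c}(-\pd_t)\zeta^*\rangle$. Fix a smooth real $\zeta^\flat$ with $\ell_c(\zeta^\flat)=1$. The operator
\[
(\eta,\ell)\mapsto\big(T(k,a)\eta+\ell\zeta^\flat,\langle\eta,\zeta\rangle\big)
\]
is invertible on $\rH^1_p(\BT)\times\BC$ at $(k_c,a_c)$, and hence nearby. Let $(\eta^{\rm r},\ell_{\xi,a}(H))$ be the preimage of $(\eta^0,0)$, and let $(\zeta_{k,a},-e(k,a))$ be that of $(0,\langle\zeta,\zeta\rangle)$. Then $T(k,a)$ is injective if and only if $e(k,a)\ne0$, and in this case
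\[
T(k,a)^{-1}\eta^0=\eta^{\rm r}+\frac{\ell_{\xi,a}(H)}{e(k,a)}\zeta_{k,a}.
\]
Differentiating $T\zeta_{k,a}=e\zeta^\flat$ and applying $\ell_c$, we find $\pd_ae(k_c,a_c)=\langle f\zeta,\zeta^*\rangle\ne0$. This gives the analytic neutral curve and the factorization of $e$. By (A2), $e(k,a)\ne0$ for $k\in\CI$ and $a<a_c$ if $\CI$ is short. We set $U_{\xi,a}=-a\CK_\xi\zeta_{k,a}$ and $\CS^{\rm r}_a(\xi)H=\CS(\xi)H-a\CK_\xi\eta^{\rm r}$. At $(k_c,a_c)$ we have $\zeta_{k,a}=\zeta$ and $\ell_{\xi,a}(H)=\ell_c(\eta^0)$, so \eqref{crit} follows from \eqref{recip}.
\end{proof}

\subsection{Existence of localized periodic solutions}
Let $a=a_c-\delta^2$ with small $\delta>0$. By (A2), $|e(k,a)|$ is comparable to $\delta^2+(k-k_c)^2$ on $\CI$. The measures $\dd\mu_\delta=\delta\,e(k,a)^{-1}\dd k$ on $\CI$ therefore have a fixed sign, and
\begin{equation}\label{mu}
\mu_\delta(\CI)=\mu_0+O(\delta^{1/2})\quad\text{with }\mu_0\ne0,\qquad\int_\CI|k-k_c|^{1/2}\,\dd|\mu_\delta|\le C\delta^{1/2}.
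\end{equation}
For real $\phi\in\rL_\infty(\CI)$ we define $U^\phi,V^\phi\in X$ by
\[
\widehat{U^\phi}(\xi)=1_\CI(k)\frac{\delta^2\phi(k)}{e(k,a)}U_{\xi,a},\qquad V^\phi=-\CS^{\rm r}_a\CN_2(U^\phi,U^\phi).
\]
We look for a solution of \eqref{flat} in the form $U=U^\phi+V^\phi+\delta^2Z$ with $Z\in X$, and set
\[
\CR(\phi,Z)=\delta^{-2}\big(\CN(U)-\CN_2(U^\phi,U^\phi)\big).
\]
By Lemma \ref{lem:split} and the $O(2)$-invariance, it suffices to solve
\begin{equation}\label{sys}
Z=-\CS_a^{\rm r}\CR(\phi,Z),\qquad\phi(k)=-\delta^{-2}\ell_{ke_1,a}\big(\widehat{\CN(U)}(ke_1)\big)\quad(k\in\CI).
\end{equation}

We shall use an elementary formula. The convolution of the arc length measures on the circles $|\xi|=k_1$ and $|\xi|=k_2$ has the density
\begin{equation}\label{circ}
\Gamma(k,k_1,k_2)=\frac{4k_1k_2}{\sqrt{((k_1+k_2)^2-k^2)(k^2-(k_1-k_2)^2)}}
\end{equation}
for $|k_1-k_2|<k<k_1+k_2$, and zero elsewhere. It is the sum of equal contributions of the two mirror-image triangles $\xi=\xi_1+\xi_2$ with $|\xi_j|=k_j$.

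\begin{lem}\label{lem:R}
For every $M>0$ there is $C_M$ such that, for small $\delta$ and on the set $\|\phi\|_{\rL_\infty}+\|Z\|_X\le M$, the $Y$-valued map $\CR$ has norm and Lipschitz constant at most $C_M\delta^{1/3}$. Moreover, $\||U-U^\phi|^\sharp\|_{\rL_1}\le C_M\delta^2$ and $\||U|\|_{\rL_2}\le C_M\delta^{1/2}$.
\end{lem}

\begin{proof}
Let $\omega(\xi)=1_\CI(k)\delta^2/(\delta^2+(k-k_c)^2)$, so that $|U^\phi|^\sharp\le C\|\phi\|_{\rL_\infty}\omega$. The substitution $s=k^2$ shows that $\Gamma(|\cdot|,k_1,k_2)$ is bounded in $\rL_{3/2}(\BR^2)$, uniformly for $k_1,k_2\in\CI$. With Minkowski's inequality we obtain
\begin{equation}\label{om}
\|\omega\|_{\rL_r}\le C\delta^{1/r}\quad(1\le r\le\infty),\qquad\|\omega*\omega\|_{\rL_1}+\|\omega*\omega\|_{\rL_{3/2}}\le C\delta^2.
\end{equation}

We claim that
\begin{equation}\label{cancel}
|V^\phi|^\sharp\le C\|\phi\|^2_{\rL_\infty}\,\omega*\omega.
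\end{equation}
Without $\sharp$ this follows from Lemmas \ref{lem:N} and \ref{lem:split}. It remains to estimate the stationary elevation for $k\le k_c/2$. The vector
\[
\mathfrak m(\xi_1,\xi_2)=\CM Q_{\xi_1,\xi_2}(U_{\xi_1,a},U_{\xi_2,a})\in\BC^2
\]
is uniformly Lipschitz for $|\xi_1|,|\xi_2|\in\CI$, and it is symmetric in $(\xi_1,\xi_2)$. Rotation by $\pi$ gives $\mathfrak m(-\xi_1,-\xi_2)=-\mathfrak m(\xi_1,\xi_2)$. Hence $\mathfrak m(\xi_1,-\xi_1)=0$ and $|\mathfrak m(\xi_1,\xi_2)|\le C|\xi_1+\xi_2|$. Thus $H=\CN_2(U^\phi,U^\phi)$ satisfies
\[
|\CM\hat H(\xi)|\le Ck\|\phi\|^2_{\rL_\infty}(\omega*\omega)(\xi),
\]
and \eqref{sing} yields \eqref{cancel}. In the same way, $|V^\phi-V^{\tilde\phi}|^\sharp\le C_M\|\phi-\tilde\phi\|_{\rL_\infty}\,\omega*\omega$.

We now expand $\delta^2\CR$ by multilinearity. By Lemma \ref{lem:N}, its part of degree $j$ is bounded by $C_M^j$ times a sum of at most $3^j$ convolutions $\omega_1*\dots*\omega_j$, where
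\[
\omega_1\in\{\omega,\ \omega*\omega,\ \delta^2|Z|\},\qquad\omega_l\in\{\omega,\ \omega*\omega,\ \delta^2|Z|^\sharp\}\quad(l\ge2).
\]
The case $j=2$, $\omega_1=\omega_2=\omega$ does not occur. By \eqref{om} and \eqref{sharp2}, each convolution has $\rL_1$ norm at most $C_M^j\delta^{\max(j,3)}$.

For the $\rL_\infty$ norm we use $\rL_3*\rL_{3/2}\subset\rL_\infty$. We have $\|\omega_1\|_{\rL_3}\le C_M\delta^{1/3}$. Unless $j=2$ and $\omega_2=\omega$, the product $\omega_2*\dots*\omega_j$ contains $\omega*\omega$ or $\delta^2|Z|^\sharp$, so its $\rL_{3/2}$ norm is at most $C_M^j\delta^{2+(j-3)_+}$. In the exceptional case $\omega_1\ne\omega$, and we use $\|\omega_1\|_{\rL_{3/2}}\le C_M\delta^2$ and $\|\omega_2\|_{\rL_3}\le C\delta^{1/3}$ instead. Summation over $j$ gives $\|\delta^2\CR\|_Y\le C_M\delta^{7/3}$.

For the Lipschitz bound, one factor at a time is replaced by a difference and the same estimates apply. The last two assertions follow from \eqref{om}, \eqref{cancel} and \eqref{sharp2}.
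\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
\emph{Step 1: solution of \eqref{sys}.} By \eqref{circ}, the second equation in \eqref{sys} is
\[
\phi(k)=\iint\mathfrak b(k,k_1,k_2,a)\phi(k_1)\phi(k_2)\,\dd\mu_\delta(k_1)\,\dd\mu_\delta(k_2)-\ell_{ke_1,a}\big(\hat\CR(ke_1)\big),
\]
where, for any triangle $\xi=\xi_1+\xi_2$ with side lengths $k,k_1,k_2$,
\[
\mathfrak b(k,k_1,k_2,a)=-\Gamma(k,k_1,k_2)\,\ell_{\xi,a}\big(Q_{\xi_1,\xi_2}(U_{\xi_1,a},U_{\xi_2,a})\big).
\]
Triangles with sides in $\CI$ are nondegenerate, so $\mathfrak b$ is smooth. It is real, since complex conjugation replaces the triangle by its negative. Set $\mathfrak b_0(k)=\mathfrak b(k,k_c,k_c,a_c)$ and $[\phi]=\int\phi\,\dd\mu_\delta$. By \eqref{crit} and (A3), $\mathfrak b_0(k_c)=-4\beta/\sqrt3\ne0$. By \eqref{mu}, $[\mathfrak b_0]=\mu_0\mathfrak b_0(k_c)+O(\delta^{1/2})$ stays away from zero. In view of \eqref{mu} and Lemma \ref{lem:R}, the equation takes the form
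\[
\phi=\mathfrak b_0[\phi]^2+\CR_1(\phi,Z),
\]
where the $\rL_\infty(\CI)$-valued map $\CR_1$ has norm and Lipschitz constant $O(\delta^{1/3})$ on bounded sets.

The function $\phi^0=\mathfrak b_0/[\mathfrak b_0]^2$ solves this equation without $\CR_1$. The operator $P\psi=\mathfrak b_0[\psi]/[\mathfrak b_0]$ is a uniformly bounded projection, so $(\mathrm I-2P)^2=\mathrm I$. With $\phi=\phi^0+\psi$, system \eqref{sys} is therefore equivalent to
\[
\psi=(\mathrm I-2P)\big(\mathfrak b_0[\psi]^2+\CR_1(\phi^0+\psi,Z)\big),\qquad Z=-\CS^{\rm r}_a\CR(\phi^0+\psi,Z).
\]
For small $\delta$, the right-hand side is a contraction of the ball of radius $\delta^{1/4}$ in $\rL_\infty(\CI)\times X$. Its fixed point has norm $O(\delta^{1/3})$.

\emph{Step 2: the solution of \eqref{NS} and its shape.} We have found $U\in X$ with $\CN(U)\in Y$ that solves \eqref{flat}, the pressure being given by Theorem \ref{thm:mr}. Since $\||U|^\sharp\|_{\rL_1}\le C\delta$, we have $|v|+|\nabla\theta|\le C\delta$ pointwise. Thus $\Phi$ is a diffeomorphism, and we obtain a solution of \eqref{NS}. Continuity and decay follow from the Riemann--Lebesgue lemma. The majorants of $U$, $w$ and $\nabla q$ lie in $\rL_1\cap\rL_\infty\subset\rL_2$. As $p\ge2$, Plancherel's theorem and Minkowski's inequality give all the asserted integrability properties except $\eta_S\in\rL_2(\BR^2)$.

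Let $\eta_{k,a}$ be the surface component of $U_{\xi,a}$. By Lemma \ref{lem:R},
\[
\eta(x',t)=2\pi\delta\int_\CI\phi(k)\,\eta_{k,a}(t)\,J_0(k|x'|)\,k\,\dd\mu_\delta(k)+O(\delta^2).
\]
From $|J_0(s)|+|J_0'(s)|\le Cs^{-1/2}$ we get $|J_0(kr)-J_0(k_cr)|\le C|k-k_c|^{1/2}$ for all $r\ge0$. Now \eqref{mu} gives \eqref{shape} with $c_*=2\pi k_c/(\mu_0\mathfrak b_0(k_c))$.

\emph{Step 3: $\eta_S\in\rL_2(\BR^2)$.} The vector field $\mathbf f=\CM\CN(U)$ on $\BR^2$ is $O(2)$-invariant, so $\hat{\mathbf f}(\xi)$ is parallel to $\xi$. Define $\chi$ by $\hat\chi=i\xi\cdot\hat{\mathbf f}/(gk^2)$. Then $g\nabla'\chi=-\mathbf f$, and $\chi\in\rL_r(\BR^2)$ for all $r>2$ by the Hausdorff--Young inequality. By \eqref{sing}, the Fourier transform of $\eta_S-\chi$ lies in $\rL_1\cap\rL_\infty$. Hence $\eta_S-\chi\in\rL_2\cap\rL_\infty$.

Let $A(x')$ be the sum of the $\rL_2(\BT\times I)$ norms, at the point $x'$, of
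\[
v,\quad\nabla v,\quad\nabla^2v,\quad\pd_tv,\quad\nabla\theta-b^{-1}\eta_Se_3,\quad\nabla^2\theta,\quad\nabla^3\theta,\quad\pd_t\theta,\quad\pd_t\nabla\theta.
\]
The Fourier transforms of these quantities are bounded in $\rL_2(\BT\times I)$ by $C|U|(\xi)$. Hence $A$ is bounded and $\|A\|_{\rL_2}\le C\delta^{1/2}$. Each term of $\CN(U)$ is a product of a bounded function, a quantity from the list, and either $\eta_S$ or a second quantity from the list. The traces that occur in $h(U)$ are controlled by $A$ through \eqref{trace}. Therefore $|\mathbf f|\le CA(A+|\eta_S|)$.

Let $2<r\le4$ and $1/s=1/2+1/r$. The constant in Sobolev's inequality stays bounded as $s\to1$, and so
\[
\|\chi\|_{\rL_r}\le C\|\mathbf f\|_{\rL_s}\le C\delta^{1/2}\big(\|A\|_{\rL_r}+\|\eta_S-\chi\|_{\rL_r}+\|\chi\|_{\rL_r}\big)
\]
with $C$ independent of $r$ and $\delta$. For small $\delta$ we absorb the last term and let $r\to2$. Fatou's lemma gives $\chi\in\rL_2$, and thus $\eta_S\in\rL_2$.
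\end{proof}

\section{On two-frequency vibration at small viscosity}\label{sec:two}

\subsection{Problem and main result}
From now on
\[
f(t)=2\cos2t+2\varepsilon\cos3t,\qquad|\varepsilon|\le1.
\]
The function $k\mapsto G_k-m_k$ has positive derivative and exactly one zero $k_0$. It is determined by the inviscid dispersion relation
\[
(g+\sigma k_0^2)\,k_0\tanh k_0b=1.
\]
We set
\[
m=m_{k_0},\qquad\gamma=\frac1{\sqrt2\,\sinh^2k_0b},\qquad c_0=\frac12\coth^2k_0b-1.
\]

\begin{thm}\label{thm:main}
Let $g,\sigma,b>0$ satisfy $\tanh^2k_0b\ne\frac12$. There are $\nu_0,\varepsilon_0>0$ such that for $0<\nu<\nu_0$ and $0<|\varepsilon|<\varepsilon_0$ there exist $k_c,a_c>0$ with the following properties.
\begin{itemize}
\item[\textup{(1)}] The flat state is linearly stable for $0\le a<a_c$. As $\nu\to0$, we have $k_c\to k_0$ and $a_c/\sqrt\nu\to\gamma$.
\item[\textup{(2)}] Conditions \textup{(A1)--(A3)} hold. Consequently, for every $a<a_c$ sufficiently close to $a_c$, problem \eqref{NS} has an oscillon with all the properties stated in Theorem \ref{thm:crit}.
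\end{itemize}
\end{thm}

For a given liquid and depth, the hypothesis on $k_0b$ excludes a single value of the physical driving frequency. Below, $o(1)$ refers to $\nu\to0$. All constants and error terms are uniform in $\nu$ and $\varepsilon$.

\subsection{The threshold}
The vibration couples time frequencies at distance $2$ or $3$. We first locate the pairs at which the symbol is small.

\begin{lem}\label{lem:pairs}
Let $\Pi_j(k,\tau)=|D_k(i\tau)D_k(i\tau+ij)|$. For small $\nu$ we have $\Pi_3\ge c\nu$ on $(0,\infty)\times\BR$. For every neighborhood $V$ of $k_0$,
\[
\nu^{-1}\inf\{\Pi_2(k,\tau)\mid k\notin V,\ \tau\in\BR\}\to\infty\qquad(\nu\to0).
\]
\end{lem}

\begin{proof}
Let $j\in\{2,3\}$ and $\tilde\tau=\tau+j$. By symmetry we may assume $\tau\ge-j/2$, so that $\tilde\tau\ge\max(1,|\tau|)$. Let $R\geq1$. We first show that, for small $\nu$, $\Pi_j\ge R\nu$ outside a compact subset of $(0,\infty)\times\BR$ that is independent of $\nu$.

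For $\tau>0$, \eqref{Dlow} shows that both factors are at least $c\nu K^2m_k\tau$ and that one of them is at least $2m_k\tau$. Since $Km_k\ge1$, we get $\Pi_j\ge c\nu\tau^2\ge R\nu$ for $\tau\ge\tau_0(R)$. Now let $\tau\le\tau_0$. For large $k$, both factors are at least $\sigma k^2-Ck\ge1$ by \eqref{Dup}. For small $k$ we have $|D_k(i\tilde\tau)|\ge m_k-G_k\ge m_k/2$ and
\[
|D_k(i\tau)|\ge\max\big(c\nu m_k|\tau|,\ g-Cm_k|\tau|\big)\ge c\nu.
\]
As $m_k\to\infty$ for $k\to0$, this gives $\Pi_j\ge R\nu$ as well.

On the remaining compact set, \eqref{Dup} gives $|D_k(i\tau)|\ge g/2$ for $|\tau|\le\tau_1$, with some $\tau_1>0$. For $|\tau|\ge\tau_1$, \eqref{Dexp} gives $|D_k(i\tau)|\ge c(\sqrt\nu+|G_k-m_k\tau^2|)$. The last inequality thus holds on the whole compact set, for $\tau$ and for $\tilde\tau$. This proves the bound for $\Pi_3$. If $j=2$, then $G_k-m_k\tau^2$ and $G_k-m_k\tilde\tau^2$ vanish simultaneously only at $(k,\tau)=(k_0,-1)$. Hence $\Pi_2\ge c\sqrt\nu$ on the part of the compact set where $k\notin V$.
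\end{proof}

\begin{lem}\label{lem:thr}
For small $\nu$ and $|\varepsilon|$ there are $k_c,a_c$ such that Theorem \ref{thm:main}\,\textup{(1)}, \textup{(A1)} and \textup{(A2)} hold. One can take $\zeta^*(t)=\zeta(-t)$ and normalize $\zeta$ so that
\begin{equation}\label{zeta}
\begin{gathered}
\zeta_{\pm1}=\e^{\pm i\pi/4}+o(1),\qquad\zeta_{\pm2}=\frac{a_c\varepsilon}{3m}\big(\e^{\mp i\pi/4}+o(1)\big),\qquad|\zeta_0|\le Ca_c^2|\varepsilon|,\\
\sum_{n\ne\pm1}(1+n^2)|\zeta_n|\le Ca_c,\qquad\sum_{n\text{ even}}(1+n^2)|\zeta_n|\le Ca_c|\varepsilon|.
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Let $0\le a\le2\gamma\sqrt\nu$. We first determine when $L=L(k,a,i\vartheta)$ fails to be injective for real $\vartheta$. By periodicity we may assume $|\vartheta|\le1/2$. Fix a short interval $V$ around $k_0$ such that $|G_k-m_k\tau^2|\ge c(1+\tau^2)$ whenever $k\in V$ and $||\tau|-1|\ge1/2$.

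\emph{Step 1: $k\notin V$.} Let $|D|$ be the Fourier multiplier with symbol $|D_k(i\vartheta+in)|$. The norm of $a|D|^{-1/2}f|D|^{-1/2}$ on $\rL_2(\BT)$ is at most
\[
2a\big(\inf_\tau\Pi_2\big)^{-1/2}+2a|\varepsilon|\big(\inf_\tau\Pi_3\big)^{-1/2}.
\]
By Lemma \ref{lem:pairs} this is less than $1$ for small $\nu$ and $|\varepsilon|$. Since $|D|^{-1}D_k(i\vartheta+\pd_t)$ is unitary, $L$ is injective.

\emph{Step 2: $k\in V$.} By \eqref{Dup} and \eqref{Dexp}, $|D_k(i\vartheta+in)|\ge c(1+n^2)$ for $n\ne\pm1$. We eliminate these modes by a Neumann series. The kernel of $L$ is then isomorphic to that of a matrix acting on the modes $n=\pm1$,
\[
\mathbf M=\begin{pmatrix}D_+&a\\a&D_-\end{pmatrix}+O(a^2),\qquad D_\pm=D_k(i\vartheta\pm i).
\]
By \eqref{Dup}, the derivative of the remainder with respect to $\vartheta$ is $O(a^2)$ too. Since $f$ is real, replacing $\vartheta$ by $-\vartheta$ conjugates $\det\mathbf M$.

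Suppose that $\det\mathbf M=0$. Then $|D_+D_-|\le C\nu$. As $|D_\pm|\ge c\sqrt\nu$ by \eqref{Dexp}, both factors are $O(\sqrt\nu)$. Hence $G_k-m_k(\vartheta\pm1)^2=O(\sqrt\nu)$, which implies $|\vartheta|+|k-k_0|\le C_1\sqrt\nu$. In this region, \eqref{Dexp} and Cauchy's estimate give
\[
D_\pm=O(\sqrt\nu),\qquad\im D_\pm=\pm\sqrt\nu(\gamma+o(1)),\qquad\pd_\vartheta D_\pm=\mp2m+o(1).
\]
Therefore $\pd_\vartheta\im\det\mathbf M=\sqrt\nu(4m\gamma+o(1))>0$. Since $\im\det\mathbf M$ is odd in $\vartheta$, we conclude that $\vartheta=0$.

For $\vartheta=0$ the elimination is valid, and holomorphic, for complex $(k,a)$ near $(k_0,0)$. Put $k=k_0+\sqrt\nu\,y$, $a=\sqrt\nu\,\alpha$ and $s=\pd_k(G_k-m_k)|_{k=k_0}>0$. By \eqref{Dexp}, $\nu^{-1/2}D_\pm\to sy-\gamma\pm i\gamma$, and thus
\[
\nu^{-1}\det\mathbf M\to(sy-\gamma)^2+\gamma^2-\alpha^2
\]
locally uniformly on $\BC^2$, together with all derivatives. We may assume $C_1>\gamma/s$. The zeros under consideration therefore lie on a curve of zeros $\alpha=\alpha_\nu(y)$ that converges in $C^2([-C_1,C_1])$ to $\alpha=((sy-\gamma)^2+\gamma^2)^{1/2}$. For small $\nu$, the function $\alpha_\nu$ has a unique minimum point, which is nondegenerate and close to $\gamma/s$. It defines $(k_c,a_c)$. At this point
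\[
\mathbf M=\gamma\sqrt\nu\left[\begin{pmatrix}i&1\\1&-i\end{pmatrix}+o(1)\right].
\]
The kernel is thus one-dimensional, and (A1) holds. A real generator with $|\zeta_1|=1$ satisfies $i\zeta_1+\overline{\zeta_1}=o(1)$. After a choice of sign, $\zeta_1=\e^{i\pi/4}+o(1)$.

\emph{Step 3: the neutral mode.} For all $n$ we have
\[
D_{k_c}(in)\zeta_n=-a_c(\zeta_{n-2}+\zeta_{n+2})-a_c\varepsilon(\zeta_{n-3}+\zeta_{n+3}).
\]
In particular $\zeta$ is smooth. Taking moduli and summing over $n\ne\pm1$, or over even $n$, gives the second line of \eqref{zeta}. The cases $n=0$ and $n=\pm2$ then give the first line, because $D_{k_c}(\pm2i)\to-3m$. Since $f$ is even, $\zeta^*(t)=\zeta(-t)$ spans the adjoint kernel, and $\langle f\zeta,\zeta^*\rangle=2+o(1)$. This completes the proof of (A2).

\emph{Step 4: stability.} Fix $k>0$. By Lemma \ref{lem:D}\,(1), the operator $D_k(\lambda+\pd_t)^{-1}f$ on $\rL_2(\BT)$ is of trace class for $\re\lambda\ge0$. The determinant of $\mathrm I+aD_k(\lambda+\pd_t)^{-1}f$ is continuous in $(a,\lambda)$ and holomorphic for $\re\lambda>0$. It has period $i$ and tends to $1$ as $\re\lambda\to\infty$, uniformly for bounded $a$. By Steps 1 and 2 it has no zeros on the imaginary axis for $0\le a<a_c$. By the argument principle, its number of zeros per period in the right half-plane is constant on $[0,a_c)$. At $a=0$ this number is zero.
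\end{proof}

\subsection{The quadratic coefficient}
Let $\xi_1+\xi_2+\xi_3=0$ with $|\xi_j|=k_c$, so that $\xi_j\cdot\xi_l=-k_c^2/2$ for $j\ne l$. For integers $n_1,n_2$ we set
\[
U^{(j)}=(in_j\Psi_{\xi_j,in_j},1)\,\e^{in_jt},\qquad
\mathfrak q(n_1,n_2)=\Lambda_{-\xi_3,n_1+n_2}\big(Q_{\xi_1,\xi_2}(U^{(1)},U^{(2)})\big).
\]
Since $\zeta$ is smooth and $\zeta^*_{-n}=\zeta_n$, we have
\begin{equation}\label{beta}
\beta=\sum_{n_1,n_2}\mathfrak q(n_1,n_2)\,\zeta_{n_1}\zeta_{n_2}\zeta_{n_1+n_2}.
\end{equation}

\begin{lem}\label{lem:q}
We have $|\mathfrak q(n_1,n_2)|\le C(1+n_1^2+n_2^2)$. If $n_1$, $n_2$ and $n_1+n_2$ are fixed and nonzero, then
\[
\mathfrak q(n_1,n_2)=\frac{c_0}2\big(n_1^2+n_1n_2+n_2^2\big)+o(1).
\]
\end{lem}

\begin{proof}
Let $\Psi=\Psi_{\xi,in}$ with $|\xi|=k_c$. For $n=0$ this field is smooth and does not involve $\nu$. For $n\ne0$, the modulus of $\kappa$ is comparable to $(|n|/\nu)^{1/2}$, and \eqref{BL} gives
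\begin{equation}\label{psi}
\begin{gathered}
\|\Psi\|_{\rL_\infty(I)}+\|\pd_z\Psi\|_{\rL_1(I)}+|\pd_z\Psi(0)|\le C,\qquad\|\pd_z^2\Psi\|_{\rL_1(I)}\le C|\kappa|,\\
|\Psi_3|\le C(z+b),\qquad|\nabla_\xi\times\Psi|\le C\big(|\kappa|\e^{-|\kappa|(z+b)/3}+\e^{|\kappa|z/3}\big).
\end{gathered}
\end{equation}
Moreover, $\Psi-\Psi_\xi^{\rm pot}\to0$ pointwise on $(-b,0]$ as $\nu\to0$.

By \eqref{recip}, we have to test the quadratic parts of $F(U)$ and $h(U)$ with $\psi=\Psi_{\xi_3,i(n_1+n_2)}$. The curvature has no quadratic part. Each viscous quadratic term is the product of $\nu$, a derivative of $\theta$, and a derivative of $v$. The latter has order at most two in $F$ and at most one in $h$. By \eqref{psi}, these terms contribute $O(\sqrt\nu(1+n_1^2+n_2^2))$.

For the inertial terms put $\mathbf c=(\nabla\Phi)^\top w$ and $\mathbf V=\rJ^{-1}(v-\pd_t\theta\,e_3)$. Then $\pd_t^\theta+w\cdot\nabla^\theta=\pd_t+\mathbf V\cdot\nabla$, and this operator maps $\Phi$ to $w$. The product rule gives
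\[
(\nabla\Phi)^\top(\pd_t^\theta w+w\cdot\nabla^\theta w)=\pd_t\mathbf c+\curl\mathbf c\times\mathbf V+\nabla\big(\tfrac12w\cdot w-w_3\pd_t\theta\big).
\]
The quadratic part of the right-hand side is
\begin{equation}\label{quad}
\pd_t\mathbf c_2+\curl v\times(v-\pd_t\theta\,e_3)+\nabla\big(\tfrac12v\cdot v-v_3\pd_t\theta\big),
\end{equation}
where $\mathbf c_2=(v\cdot\nabla\theta)e_3+v_3\nabla\theta-(\pd_z\theta)v$. By \eqref{psi}, each of the three terms contributes $O(1+n_1^2+n_2^2)$. It remains to find their limits.

The vorticity of each mode is horizontal. Hence every summand of $(\curl v\times(v-\pd_t\theta\,e_3))\cdot\psi$ contains $v_3-\pd_t\theta$ or $\psi_3$, and both are $O(z+b)$. By \eqref{psi}, the second term of \eqref{quad} contributes $O(\sqrt\nu)$.

Since $\psi$ is solenoidal with $\psi_3(0)=1$, the third term contributes the value of $\frac12v\cdot v-v_3\pd_t\theta$ at $z=0$, which equals $\frac12(v'\cdot v'-v_3^2)$ there. By \eqref{pot}, any two $\Psi,\tilde\Psi$ of the three profiles satisfy
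\begin{equation}\label{c0}
(\Psi'\cdot\tilde\Psi'-\Psi_3\tilde\Psi_3)(0)\to\tfrac12m^2k_0^2-1=c_0.
\end{equation}
The third contribution therefore tends to $-\frac12c_0n_1n_2$.

Finally, $\mathbf c_2\cdot\psi=\nabla\theta\cdot\big(\psi_3v+v_3\psi-(v\cdot\psi)e_3\big)$. By dominated convergence we may replace $v$ and $\psi$ by the corresponding potential flows. For two irrotational solenoidal fields the vector in parentheses is solenoidal. Since $\theta$ vanishes at $z=-b$, the integral over $I$ equals the value of $\eta\,(v_3\psi_3-v'\cdot\psi')$ at $z=0$. We symmetrize in the two modes, apply $\pd_t$ and use \eqref{c0}. The first contribution tends to
\[
i(n_1+n_2)\cdot\tfrac12(in_1+in_2)\cdot(-c_0)=\tfrac12c_0(n_1+n_2)^2.
\]
Adding the three limits proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:thr} and Theorem \ref{thm:crit}, only (A3) remains to be shown. In each term of \eqref{beta}, at least one of the indices $n_1$, $n_2$, $n_1+n_2$ is even. By \eqref{zeta} and Lemma \ref{lem:q}, the terms in which fewer than two indices belong to $\{\pm1\}$ sum to $O(a_c^2|\varepsilon|)$. In the other terms the even index is $0$ or $\pm2$, and those with index $0$ are $O(a_c^2|\varepsilon|)$ as well. There remain the pairs
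\[
(n_1,n_2)=\pm(1,1),\quad\pm(2,-1),\quad\pm(-1,2),
\]
for each of which $\mathfrak q=\frac32c_0+o(1)$. Hence
\[
\beta=3c_0\re\big(\zeta_1^2\zeta_2+2|\zeta_1|^2\zeta_2\big)+o(1)\,a_c\varepsilon
=a_c\varepsilon\Big(\frac{3c_0}{\sqrt2\,m}+o(1)\Big).
\]
The hypothesis $\tanh^2k_0b\ne\frac12$ means $c_0\ne0$. Thus $\beta\ne0$ for $\varepsilon\neq0$ and all small $\nu$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ANR} A.\,S. Alnahdi, J. Niesen, A.\,M. Rucklidge, Localized patterns in periodically forced systems, \emph{SIAM J. Appl. Dyn. Syst.} 13 (2014).
\bibitem{ATWY} D. Altizio, I. Tice, X. Wu, T. Yasuda, The nonlinear stability regime of the viscous Faraday wave problem, \emph{Quart. Appl. Math.} 78 (2020); arXiv:1905.04747.
\bibitem{AF} H. Arbell, J. Fineberg, Temporally harmonic oscillons in Newtonian fluids, \emph{Phys. Rev. Lett.} 85 (2000).
\bibitem{Be1} J.\,T. Beale, The initial value problem for the Navier--Stokes equations with a free surface, \emph{Comm. Pure Appl. Math.} 34 (1981).
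\bibitem{Be2} J.\,T. Beale, Large-time regularity of viscous surface waves, \emph{Arch. Rational Mech. Anal.} 84 (1984).
\bibitem{BU} T.\,B. Benjamin, F. Ursell, The stability of the plane free surface of a liquid in vertical periodic motion, \emph{Proc. Roy. Soc. London A} 225 (1954).
\bibitem{CV} P. Chen, J. Vi\~nals, Amplitude equation and pattern selection in Faraday waves, \emph{Phys. Rev. E} 60 (1999).
\bibitem{dL} K. de Leeuw, On $L_p$ multipliers, \emph{Ann. of Math.} 81 (1965).
\bibitem{EF} W.\,S. Edwards, S. Fauve, Patterns and quasi-patterns in the Faraday experiment, \emph{J. Fluid Mech.} 278 (1994).
\bibitem{EKS1} T. Eiter, M. Kyed, Y. Shibata, On periodic solutions for one-phase and two-phase problems of the Navier--Stokes equations, \emph{J. Evol. Equ.} 21 (2021); arXiv:1909.13558.
\bibitem{EKS} T. Eiter, M. Kyed, Y. Shibata, Periodic $\rL_p$ estimates by $\sR$-boundedness: Applications to the Navier--Stokes equations, arXiv preprint (2022).
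\bibitem{Fa} M. Faraday, On a peculiar class of acoustical figures; and on certain forms assumed by groups of particles upon vibrating elastic surfaces, \emph{Philos. Trans. Roy. Soc. London} 121 (1831).
\bibitem{HLT} D.\,J. Hill, D.\,J.\,B. Lloyd, M.\,R. Turner, Localised radial patterns on the free surface of a ferrofluid, \emph{J. Nonlinear Sci.} 31 (2021).
\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar, L. Weis, \emph{Analysis in Banach Spaces, Vol.~I}, Springer, 2016.
\bibitem{Kn} E. Knobloch, Spatially localized structures in dissipative systems: open problems, \emph{Nonlinearity} 21 (2008).
\bibitem{Ku} K. Kumar, Linear theory of Faraday instability in viscous liquids, \emph{Proc. Roy. Soc. London A} 452 (1996).
\bibitem{KT} K. Kumar, L.\,S. Tuckerman, Parametric instability of the interface between two fluids, \emph{J. Fluid Mech.} 279 (1994).
\bibitem{LT} G. Leoni, I. Tice, Traveling wave solutions to the free boundary incompressible Navier--Stokes equations, \emph{Comm. Pure Appl. Math.} 76 (2023); arXiv:1912.10091.
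\bibitem{Li} O. Lioubashevski, Y. Hamiel, A. Agnon, Z. Reches, J. Fineberg, Oscillons and propagating solitary waves in a vertically vibrated colloidal suspension, \emph{Phys. Rev. Lett.} 83 (1999).
\bibitem{LS} D.\,J.\,B. Lloyd, B. Sandstede, Localized radial solutions of the Swift--Hohenberg equation, \emph{Nonlinearity} 22 (2009).
\bibitem{MS} K. McQuighan, B. Sandstede, Oscillons in the planar Ginzburg--Landau equation with 2:1 forcing, \emph{Nonlinearity} 27 (2014).
\bibitem{Sch} A. Scheel, Radially symmetric patterns of reaction-diffusion systems, \emph{Mem. Amer. Math. Soc.} 165 (2003).
\bibitem{SG} A.\,C. Skeldon, G. Guidoboni, Pattern selection for Faraday waves in an incompressible viscous fluid, \emph{SIAM J. Appl. Math.} 67 (2007).
\bibitem{UMS} P.\,B. Umbanhowar, F. Melo, H.\,L. Swinney, Localized excitations in a vertically vibrated granular layer, \emph{Nature} 382 (1996).
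\bibitem{We} L. Weis, Operator-valued Fourier multiplier theorems and maximal $L_p$-regularity, \emph{Math. Ann.} 319 (2001).
\end{thebibliography}
\end{document}
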